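\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\img}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}

\begin{document}
\title{On period domains of $2$-Calabi-Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
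 Every component of the stability manifold of an indecomposable
 $2$-Calabi-Yau category is a Galois covering of a period domain with
 root hyperplanes removed. The domain either comes from a convex cone or
 is Bridgeland's domain for a lattice of signature $(2,n)$. A Hodge index
 theorem for noncommutative Calabi-Yau surfaces follows.
\end{abstract}

\section{Introduction}

The stability manifold of a triangulated category \cite{Br1} maps by a
local isomorphism to a space of central charges. For Calabi-Yau surfaces,
mirror symmetry suggests that this map is a covering of a period domain
from which the hyperplanes of spherical objects have been removed.

This has been established one family at a time: for Kleinian
singularities in \cite{Th}, \cite{Br3}, \cite{Ok}, and \cite{IUU}, for
preprojective algebras in \cite{Ik}, for orbifold elliptic quotients in
\cite{Ro}, for K3 and abelian surfaces in \cite{Br2} and \cite{HMS}, and
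for Kuznetsov components in \cite{BL} and \cite{PPZ}. Each proof starts
from a known heart and known stable objects, and most concern one
distinguished component. Okada \cite{Ok} studied arbitrary $2$-Calabi-Yau
categories and showed that the cotangent bundle of ${\mathbb P}^1$ has no
other component. Ouchi \cite{Ou} recently showed that all components for
a twisted K3 surface are related by autoequivalences. Fan, Lee, and Li
\cite{FLL} give a criterion for contractibility, and announce that it
applies to K3 categories, extending \cite{BB}. They take the signature
$(2,n)$ and the covering property as hypotheses.

We show that the covering property and the shape of the period domain
follow from the Calabi-Yau structure alone. The notation is explained in
Section \ref{sec:def}.

\begin{mainthm}
 Let $\cT$ be an indecomposable $2$-Calabi-Yau category and $\Sigma$ any
 connected component of $\Stab_\Lambda(\cT)$. Let $\Delta$ be the set of
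 classes of spherical objects that are stable somewhere in $\Sigma$.
 There is a connected open set $\Omega\subset\Hom(\Lambda,\bC)$, in which
 the hyperplanes $\alpha^\perp$, $\alpha\in\Delta$, are locally finite,
 such that the central charge
 \[
  \Sigma\longrightarrow\Omega\setminus\bigcup_{\alpha\in\Delta}\alpha^\perp
 \]
 is a Galois covering. Its group is generated by $[2]$ and the squares of
 the twists in these spherical objects. One of the following holds.
 \begin{itemize}
  \item[(I)] $\Omega$ is a component of $\{Z:\Ker Z\cap C=0\}$ for a
   closed convex cone $C\subset\Lambda_\bR$. The cone is invariant under
   the reflections in $\Delta$, the Mukai pairing is nonnegative on
   $C\times C$, and $C\cap-C$ is a subspace of its radical of dimension
   at most two.
  \item[(II)] The Mukai pairing is nondegenerate of signature $(2,n)$,
   and $\Omega$ is one of the two components of the set of
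   $Z=\pr{x+iy}{\cdot}$ such that $x$ and $y$ span a positive definite
   plane.
 \end{itemize}
\end{mainthm}

In case (I), Dynkin quivers give $C=0$, and the cotangent bundle of
${\mathbb P}^1$ gives a ray. Wild quivers give pointed cones with
interior. The cotangent bundle of a curve of positive genus gives a plane
or a half-plane. Case (II) is that of projective K3 and abelian surfaces.

For numerical stability conditions, it follows that either $\cT$ has a
heart built from nilpotent modules over preprojective algebras, or (II)
holds. If $\cT$ is smooth and proper, only (II) is possible. Thus the
existence of one numerical stability condition implies the Hodge index
theorem for $\cT$ (Corollary \ref{cor:hodge}). If $\cT$ has no spherical
objects, every component is contractible (Corollary \ref{cor:contr}).

We do not prove that $\Stab_\Lambda(\cT)$ is connected, or that $\Sigma$
is simply connected when $\Delta\neq\emptyset$. Nor do we claim that
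$\Delta$ contains every class of square $-2$; for quivers it need not.

Section 2 treats objects of a single phase. In Section 3 we show that
classes of stable objects survive all wall-crossings, and deduce a
convexity property of the classes on which no central charge vanishes.
Section 4 derives the classification from this property. No moduli spaces
are used.

\subsection{Definitions}\label{sec:def}

\subsubsection{Categories}
Throughout, $\cT\neq0$ is the homotopy category of a pretriangulated dg
category over $\bC$, with $\oplus_i\Hom^i(E,F)$ finite-dimensional, and
with a right $2$-Calabi-Yau structure in the sense of \cite{BD}. In
particular, $\Hom^i(E,F)\cong\Hom^{2-i}(F,E)^*$. This is the dg version
of the hypothesis of \cite{Ok}. It holds for compactly supported sheaves
on symplectic surfaces, derived preprojective algebras, and Kuznetsov
components; see \cite{Da}. We call $\cT$ {\it indecomposable} if it is
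not an orthogonal sum of two nonzero triangulated subcategories.

We fix a surjection $K(\cT)\to\Lambda$, $E\mapsto[E]$, onto a lattice of
finite rank through which the Euler form $\chi$ factors. The {\it Mukai
pairing} is $\pr{\cdot}{\cdot}=-\chi$. We write $x^2=\pr xx$, and
$\Rad\subset\Lambda_\bR$ for the radical. The {\it numerical} case is
$\Rad=0$. We fix a norm on $\Lambda_\bR$. Kernels of central charges are
taken in $\Lambda_\bR$, and $\alpha^\perp=\{Z:Z(\alpha)=0\}$.

\subsubsection{Stability conditions}
The manifold $\Stab_\Lambda(\cT)$ consists of the stability conditions
$\sigma=(Z,\cP)$ with $Z\in\Hom(\Lambda,\bC)$ that have the support
property: $|Z(E)|\geq c\|[E]\|$ for some $c>0$ and all stable $E$. We use
the following standard facts (\cite[Theorem 7.1]{Br1}, \cite[Section
9]{Br2}, \cite{Ba}).
\begin{itemize}
 \item[(F1)] A ball around $Z$, whose radius depends only on $c$, lifts
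  to a neighborhood of $\sigma$.
 \item[(F2)] Let $0\neq v\in\Lambda$. For $\sigma'=(Z',\cP')$ close
  enough to $\sigma$, every $\sigma'$-semistable object of class $v$ is
  $\sigma$-semistable. An object $E\in\cP(\phi)$ of class $v$ is
  $\sigma'$-stable if and only if $\img(Z'(A)/Z'(v))<0$ for all
  $0\neq A\subsetneq E$ in $\cP(\phi)$.
 \item[(F3)] Along a path on which $\img Z$ is constant, $\cP((0,1))$ and
  $\cP(1)$ are constant.
\end{itemize}
We say that $Z$ {\it aligns} $x,y\in\Lambda_\bR$ if
$Z(x)/Z(y)\in\bR_{>0}$.

\subsubsection{Stable objects and spherical objects}
For a stable object $E$, the number $[E]^2=\dim\Hom^1(E,E)-2$ is even
(\cite[Section 3]{Ok}). So either $[E]^2\geq0$, or $[E]^2=-2$ and $E$ is
spherical. For non-isomorphic stable objects of the same phase, only
$\Hom^1$ can be nonzero, and
\begin{equation}\label{eq:same}
 \pr{[E]}{[F]}=\dim\Hom^1(E,F)\geq0.
\end{equation}
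A spherical object $S$ of class $\alpha$ has a twist functor $T_S$
\cite{ST}. It sends $S$ to $S[-1]$ and acts on $\Lambda$ by the
reflection $s_\alpha(x)=x+\pr x\alpha\alpha$.

\section{Objects of a single phase}

\subsection{Duality}
We use the following formality theorem; see \cite[Section 4]{Da}, and
\cite{BGV} for an earlier version.

\begin{thm}\label{thm:formal}
 Let $E_1,\dots,E_k$ be non-isomorphic stable objects of the same phase.
 Then the dg endomorphism algebra of $\oplus E_j$ is formal. The
 extension closure of the $E_j$ is equivalent to the category of
 finite-dimensional nilpotent modules over a preprojective algebra, with
 the $E_j$ as simple modules.
\end{thm}

Exchanging each arrow with its opposite is an anti-automorphism of a
preprojective algebra. Together with the linear dual, it gives an exact
contravariant equivalence $D$ of this extension closure with itself. It
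fixes each $E_j$, so it preserves classes in $\Lambda$.

\begin{defin}
 A pair $(\sigma,\phi)$ is {\it planar} if the $v\in\Lambda$ with
 $Z(v)\in\bR e^{i\pi\phi}$ span a real plane. Fix a nonzero alternating
 form $\det$ on this plane. For $\epsilon=\pm$, a nonzero
 $E\in\cP(\phi)$ is {\it $\epsilon$-stable} if
 $\epsilon\det([A],[E])<0$ for all $0\neq A\subsetneq E$ in $\cP(\phi)$.
\end{defin}

On this plane, $\img(Z'(a)\overline{Z'(b)})=\lambda(Z')\det(a,b)$ for a
function $\lambda$ whose zero set is a smooth real hypersurface through
$Z$. By (F2), $E$ is $\epsilon$-stable if and only if it is stable near
$\sigma$ on the side $\epsilon\lambda>0$.

\begin{lem}\label{lem:dual}
 If there is an $\epsilon$-stable object of class $v$, then there is a
 $(-\epsilon)$-stable object of class $v$.
\end{lem}
\begin{proof}
 Let $E$ be the given object, and define $D$ using its stable factors.
 The subobjects of $DE$ have classes $v-[A]$ with $A\subset E$, and
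 $\det(v-[A],v)=-\det([A],v)$.
\end{proof}

\subsection{Reflections}
The next two lemmas are versions of the reflection functors of \cite{BK}
and \cite{SY}; compare \cite[Section 6]{BM}.

\begin{lem}\label{lem:twist}
 Let $S$ be a spherical simple object of a heart, and $\cA$ a Serre
 subcategory of the heart containing $S$. Then $T_S$ is an equivalence
 from $\{X\in\cA:\Hom(X,S)=0\}$ to $\{X\in\cA:\Hom(S,X)=0\}$.
\end{lem}
\begin{proof}
 If $\Hom(X,S)=0$, then $\Hom^i(S,X)=0$ for $i\neq0,1$. The evaluation
 $\Hom(S,X)\otimes S\to X$ is injective, and $T_SX$ is an extension of
 $\Hom^1(S,X)\otimes S$ by its cokernel. Also,
 $\Hom(S,T_SX)=\Hom(S[1],X)=0$. The argument for $T_S^{-1}$ is dual.
\end{proof}

\begin{lem}\label{lem:reflect}
 Let $(\sigma,\phi)$ be planar and $S\in\cP(\phi)$ a stable spherical
 object of class $\alpha$. If $v\neq\alpha$ is the class of a $+$-stable
 object of $\cP(\phi)$, then so is $s_\alpha v$.
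\end{lem}
\begin{proof}
 Since $v^2\geq-2$, the class $v$ is not a multiple of $\alpha$. Choose
 $\epsilon$ with $\epsilon\det(\alpha,v)<0$. By Lemma \ref{lem:dual},
 there is an $\epsilon$-stable $E$ of class $v$. The kernel of a nonzero
 map $E\to S$ would destabilize $E$. So $E'=T_SE$ lies in $\cP(\phi)$,
 and has class $v'=s_\alpha v$. By Lemma \ref{lem:dual}, it suffices to
 show that $E'$ is $(-\epsilon)$-stable.

 Suppose that $0\neq A\subsetneq E'$ and $\epsilon\det([A],v')\leq0$. If
 $S\subset E'/A$, replace $A$ by the preimage of $S$. This strictly
 decreases $\epsilon\det([A],v')$, so $A$ remains a proper subobject.
 Hence we may assume $\Hom(S,E'/A)=0$. By Lemma \ref{lem:twist},
 $T_S^{-1}A$ is then a nonzero proper subobject of $E$. But
 $\epsilon\det(s_\alpha[A],v)=-\epsilon\det([A],v')\geq0$, a
 contradiction.
\end{proof}

\section{Stability conditions and roots}

From now on, $\Sigma$ is a connected component of $\Stab_\Lambda(\cT)$.

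\begin{defin}
 A {\it root} is the class of an object that is stable at some point of
 $\Sigma$. Let $R$ be the set of roots, so that
 $\Delta=\{\alpha\in R:\alpha^2=-2\}$. Let $I$ be the set of $x$ in the
 closure of $\bR\cdot R$ with $x^2\geq0$.
\end{defin}

The set $R=-R$ spans $\Lambda$. The limit directions of $\Delta$ are
isotropic, so the closure of $\bR\cdot R$ is $I\cup\bR\cdot\Delta$.

\subsection{The covering property}
For K3 surfaces, the next statement corresponds to the invariance of
counting invariants in \cite{To}.

\begin{prop}\label{prop:inv}
 Let $v\in R$. Stable objects of class $v$ exist on a dense open subset
 of $\Sigma$, and semistable ones exist everywhere on $\Sigma$. If
 $\sigma\in\Sigma$, $(\sigma,\phi)$ is planar, and
 $Z(v)\in\bR_{>0}e^{i\pi\phi}$, then $\cP(\phi)$ has a $+$-stable object
 of class $v$.
\end{prop}
\begin{proof}
 Let $\Sigma_v$ be the closure of the nonempty open set where stable
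 objects of class $v$ exist. Let $\Sigma'\subset\Sigma$ be the set where
 $Z(v)\neq0$ and the $w\in\Lambda$ with $Z(w)\in\bR Z(v)$ span at most a
 plane. Its complement is a countable union of submanifolds of
 codimension two, so $\Sigma'$ is dense and connected.

 Let $\sigma\in\Sigma'\cap\Sigma_v$. By (F2), some $E\in\cP(\phi)$ of
 class $v$ is stable at a point near $\sigma$. If the above span is a
 line, then $E$ is $\sigma$-stable. If it is a plane, then $E$ is
 $\epsilon$-stable for some $\epsilon$, and Lemma \ref{lem:dual} provides
 a stable object on the other side. In both cases $\sigma$ is an interior
 point of $\Sigma_v$. Hence $\Sigma'\subset\Sigma_v$, and
 $\Sigma_v=\Sigma$. The other assertions follow from (F2) and Lemma
 \ref{lem:dual}.
\end{proof}

By the support property, no central charge in $\Sigma$ vanishes at a
nonzero point of the closure of $\bR\cdot R$.

\begin{defin}
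 The {\it period domain} $\Omega$ is the component of the open set
 $\{Z:\Ker Z\cap I=0\}$ that contains the central charges of $\Sigma$.
 Let $\Omega_0=\Omega\setminus\bigcup_{\alpha\in\Delta}\alpha^\perp$.
\end{defin}

\begin{prop}\label{prop:cover}
 The hyperplanes $\alpha^\perp$ are locally finite in $\Omega$, and
 $\Sigma\to\Omega_0$ is a covering.
\end{prop}
\begin{proof}
 If infinitely many hyperplanes accumulated at $Z\in\Omega$, a limit
 direction of their roots would lie in $\Ker Z\cap I$. So they are
 locally finite, and $\Omega_0$ is open and connected. Each point of
 $\Omega_0$ has a neighborhood on which $|Z(v)|\geq c\|v\|$ for one $c>0$
 and all $v\in R$. This $c$ serves for all points of $\Sigma$ over the
 neighborhood, so (F1) applies uniformly.
\end{proof}

\subsection{Positivity}

Let $\sigma\in\Sigma$ and let $(\sigma,\phi)$ be planar. Let $R_\phi$ be
the set of roots $v$ with $Z(v)\in\bR_{>0}e^{i\pi\phi}$. Call
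$\alpha\in R_\phi\cap\Delta$, and its reflection, {\it simple} if
$\alpha$ is the class of a stable object of $\cP(\phi)$. By Proposition
\ref{prop:inv} and Lemma \ref{lem:reflect},
\begin{equation}\label{eq:perm}
 s_\alpha(R_\phi\setminus\{\alpha\})\subset R_\phi
 \quad\text{for simple }\alpha.
\end{equation}
So we can reduce a root $e\in R_\phi$ as in Kac-Moody theory. The class
$e$ is a sum of classes of stable objects of $\cP(\phi)$. Suppose it
pairs negatively with a stable object of $\cP(\phi)$. By \eqref{eq:same},
the class of that object is a simple $\alpha$ with
$|Z(\alpha)|\leq|Z(e)|$. Unless $e=\alpha$, replace $e$ by $s_\alpha e$,
which lowers $|Z(e)|$ by at least $|Z(\alpha)|$. We arrive at a product
$w$ of simple reflections such that
\begin{equation}\label{eq:reduce}
 \pr{we}{R_\phi}\geq0\ \text{ if }e^2\geq0,
 \qquad we\text{ is simple if }e\in\Delta.
\end{equation}
The number of reflections and the norms of their roots are bounded in
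terms of $|Z(e)|$ and the constant $c$ of the support property.

\begin{lem}\label{lem:aligned}
 Suppose that $Z\in\Omega_0$ aligns $e\in R$ and $u\in I$. If $e^2\geq0$,
 then $\pr eu\geq0$. If $e\in\Delta$, then $Z$ aligns $e$ and $s_eu$.
\end{lem}
\begin{proof}
 If $u$ is a multiple of $e$, then $e^2\geq0$ and the claim is clear.
 Otherwise, write $u$ as a limit of positive multiples of roots $v_n$,
 where either all $v_n^2\geq0$ or $\|v_n\|\to\infty$. Choose $Z_n\to Z$
 that aligns $e$ and $v_n$ and is otherwise general. Lift it to $\Sigma$
 to get a planar pair $(\sigma_n,\phi_n)$ with $e,v_n\in R_{\phi_n}$.

 Take $w_n$ as in \eqref{eq:reduce}. Only finitely many words in
 reflections occur. If $e\in\Delta$, the same is true of the words
 $s_e=w_n^{-1}s_{w_ne}w_n$. By \eqref{eq:perm}, these words keep $v_n$ in
 $R_{\phi_n}$, unless $v_n$ belongs to a fixed finite subset of $\Delta$.
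 For large $n$ it does not.

 So if $e^2\geq0$, then $\pr e{v_n}=\pr{w_ne}{w_nv_n}\geq0$. If
 $e\in\Delta$, then $s_ev_n\in R_{\phi_n}$. In the limit, $s_eu\in I$ and
 $Z(s_eu)/Z(e)\geq0$. This number is nonzero because $Z\in\Omega$.
\end{proof}

For $x\in\Lambda_\bR$ and $t\geq0$, put $g_{x,t}(y)=y+t\pr yxx$.

\begin{prop}\label{prop:flow}
 Let $e\in R$ and $t\geq0$, with $t\leq1$ if $e\in\Delta$. Then
 $Z\circ g_{e,t}\in\Omega$ for all $Z\in\Omega$.
\end{prop}
\begin{proof}
 By continuity in $t$, it suffices to show $Z(g_{e,t}u)\neq0$ for
 $0\neq u\in I$. First let $Z\in\Omega_0$. If $Z(u)+t\pr ueZ(e)=0$, then
 $Z$ aligns $e$ with $u$ or $-u$. For $e^2\geq0$ this contradicts Lemma
 \ref{lem:aligned}. It does so for $e\in\Delta$ too, since
 $g_{e,t}u=(1-t)u+ts_eu$.

 Thus the hyperplane $(g_{e,t}u)^\perp$ misses $\Omega_0$. If it met
 $\Omega$, it would equal some $\alpha^\perp$. This is impossible, because
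 $(g_{e,t}u)^2=u^2+(2t+t^2e^2)\pr ue^2\geq0$.
\end{proof}

\begin{cor}\label{cor:W}
 Each $\alpha^\perp$, $\alpha\in\Delta$, meets $\Omega$. The group $W$
 generated by the $s_\alpha$ preserves $\Omega$ and $R$.
\end{cor}
\begin{proof}
 Taking $t=1/2$ and $t=1$ gives the claims on $\Omega$. Let
 $v\neq\pm\alpha$ be a root. Near a general point of
 $\alpha^\perp\cap\Omega$, the argument of $Z(\alpha)/Z(v)$ is arbitrary.
 So there is a planar pair with $\alpha,v\in R_\phi$. By
 \eqref{eq:reduce}, $s_\alpha$ is a product of simple reflections. By
 \eqref{eq:perm}, these preserve $R_\phi\cup-R_\phi$.
\end{proof}

\begin{defin}
 The {\it hull} $J\subset\Lambda_\bR$ consists of $0$ and of all $x$ such
 that $Z(x)\neq0$ for every $Z\in\Omega$.
\end{defin}

The hull contains $I$ and is invariant under $W$ and real scalars. It is
closed because $\Omega$ is open.

\begin{prop}\label{prop:hull}
 Let $x,y\in J$. Then $x^2\geq0$. If $\pr xy>0$, then $x+y\in J$.
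\end{prop}
\begin{proof}
 The maps $g_{e,t}$ of Proposition \ref{prop:flow} preserve $J$. For
 $u\in I$ and $t\geq0$, the map $g_{u,t}$ is a limit of such maps, so it
 preserves $J$. It is invertible, having determinant $1+tu^2$.

 Let $0\neq x\in J$, and suppose that $Z\in\Omega$ aligns $x$ and
 $u\in I$. Then $Z(x)+t\pr xuZ(u)\neq0$ for all $t\geq0$, so
 $\pr xu\geq0$. We now exchange the roles of $x$ and $u$. The last
 inequality shows that $Z(u)+t\pr uxZ(x)\neq0$ for all $Z\in\Omega$,
 $0\neq u\in I$, and $t\geq0$. Hence $Z\circ g_{x,t}\in\Omega$. So
 $g_{x,t}$ maps $J\setminus0$ to itself for every $t\geq0$. Apply this to
 $x$ and to $y$.
\end{proof}

\subsection{Twist functors}

\begin{lem}\label{lem:meridian}
 Let $\alpha\in\Delta$. A lift to $\Sigma$ of a small loop around a
 general point of $\alpha^\perp\cap\Omega$ joins a point $\sigma$ to
 $T_S^{\pm2}\sigma$, where $S$ is $\sigma$-stable of class $\alpha$.
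\end{lem}
\begin{proof}
 Take $Z_*\in\alpha^\perp\cap\Omega$ such that $\img Z_*$ vanishes on no
 lattice vector outside $\bZ\alpha$. Put
 $Z_z=Z_*-\frac z2\pr\cdot\alpha$. Then $Z_z(\alpha)=z$ and
 $Z_{-z}=Z_z\circ s_\alpha$. For small $z$ we have $|Z_z(v)|\geq c\|v\|$
 for all roots $v\neq\pm\alpha$, with $c$ independent of $z$. So over
 small $z\neq0$, a semistable object $S$ of class $\alpha$ is stable. By
 \eqref{eq:same}, it is unique up to shift.

 Let $\sigma_r$ lift the segment $z=r>0$, and give $S$ phase $0$. Continue
 $\sigma_r$ along $z=re^{i\pi s}$, $0\leq s\leq1$, to $\sigma'_r$. Along
 this arc $S$ has phase $s$. By (F3), the hearts
 $\cA=\cP_{\sigma_r}([0,1))$ and $\cA'=\cP_{\sigma'_r}((0,1])$ do not
 depend on $r$.

 Fix $X\in\cA$. The logarithmic derivatives in $s$ of the $Z_z(v)$,
 $v\in R$, are bounded independently of $r$. Hence so is the mass of $X$
 along the arc. The stable factors of $X$, other than shifts of $S$,
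 therefore have classes in a fixed finite set. For small $r$, their phases
 stay at distance at least some $\eta>0$ from $\bZ$. The extreme phases of
 $X$ are continuous in $s$, so they remain in
 $[\min(\eta,s),\max(1-\eta,s)]$. Thus $X\in\cA'$. Nested hearts are
 equal, so $\cA=\cA'$.

 The heart of $T_S\sigma_r$ is generated by $S$ and
 $T_S\cP_{\sigma_r}((0,1))$. By Lemma \ref{lem:twist}, it is contained in
 $\cA$. So $T_S\sigma_r$ and $\sigma'_r$ have the same heart and central
 charge, and are equal. Repeat this for the second half of the loop.
\end{proof}

\section{Period domains}

In this section $\cT$ is indecomposable. Let $R_0=R\cap\Rad$. Join two
roots outside $R_0$ if their pairing is nonzero, and call the connected
components of this graph {\it types}. The spans of the types give an
orthogonal direct sum decomposition of $\Lambda_\bR/\Rad$. So there are
finitely many types $R_1,\dots,R_m$, and each is $W$-invariant.

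\subsection{Roots of one type}

Fix $i\geq1$. Let $L\subset\Lambda_\bR$ be the span of $R_i$, and let
$I_i$ be the intersection of $I$ with the closure of $\bR\cdot R_i$. A
vector of $L$ that is orthogonal to $L$ lies in $\Rad$.

\begin{prop}\label{prop:type}
 One of the following holds.
 \begin{itemize}
  \item[(a)] There is a $W$-invariant closed convex cone $C_i\subset J$
   with $I_i\subset C_i\cup-C_i$, $\pr{C_i}{C_i}\geq0$, and
   $C_i\cap-C_i\subset\Rad$. If $\delta\in\Rad$ and
   $e+\bZ\delta\subset R_i$ for some $e$, then $\bR\delta\subset C_i$.
  \item[(b)] $L$ is nondegenerate of signature $(2,n)$, and
   $J\cap L=\{x\in L:x^2\geq0\}$.
 \end{itemize}
\end{prop}
\begin{proof}
 {\it Step 1: the case $I_i\subset\Rad$.} Here $R_i\subset\Delta$. If two
 roots of $R_i$ had $|\pr\alpha\beta|>2$, an orbit of $s_\alpha s_\beta$
 would give a nonzero vector of $I_i$ in the nondegenerate plane they
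 span. So all pairings are bounded, and $R_i$ is finite modulo $\Rad$.

 Let $C_i$ be the span of the differences
 $\delta=\alpha'-\alpha\in\Rad$ with $\alpha,\alpha'\in R_i$. Then $R_i$
 lies in finitely many cosets of $C_i$, so $I_i\subset C_i$. We have
 $s_\alpha s_{\alpha'}(x)=x+\pr x\alpha\delta$. So $W$ contains the maps
 $x\mapsto x+\pr x{w\alpha}\delta$ for all $w\in W$. By connectedness of
 $R_i$, the orbit $W\alpha$ spans $L$. Hence $R_i$ contains a translate of
 a lattice spanning $C_i$. This gives $C_i\subset I_i\subset J$, and (a)
 holds.

 From now on, let $I_i\not\subset\Rad$ and put $K=J\cap L$. We use
 Proposition \ref{prop:hull} repeatedly.

 {\it Step 2: $K$ has interior points in $L$.} Take a convex cone
 $M\subset K$, not contained in $\Rad$, whose span $U$ has maximal
 dimension. Suppose that $y\in K$ is not orthogonal to $U$. After changing
 the sign of $y$, the cone $M'=\{x\in M:\pr xy>0\}$ spans $U$. Since
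 $M'+\bR_{\geq0}y\subset K$, maximality gives $y\in U$.

 Now suppose that $e\in R_i$ has $\pr ex\neq0$ for some $x\in M$. If
 $e^2\geq0$, take $y=e$. Otherwise take $y=s_ex$, for which
 $\pr yx=x^2+\pr xe^2>0$. In both cases $e\in U$. At least one such $e$
 exists, and $R_i$ is connected, so $U=L$.

 Let $K^\circ$ be the set of interior points of $K$ outside $\Rad$. Since
 $x^2\geq0$ on $K$, we have $x^2>0$ on $K^\circ$.

 {\it Step 3: if $\pr xu\neq0$ for all $x\in K^\circ$ and
 $u\in K\setminus\Rad$, then (a) holds.} Fix $x\in K^\circ$ and put
 $K^+=\{u\in K:\pr xu>0\}$. Then $K\setminus\Rad=K^+\cup-K^+$. Let
 $u,u'\in K^+$ and $s>0$. We have $u+sx'\in K$ for all $x'$ near $x$, so
 $u+sx\in K^\circ$. Hence $\pr{u+sx}{u'}$ never vanishes. It is positive
 for large $s$, so it is always positive, and $u+sx+u'\in K$. Letting
 $s\to0$ gives $\pr u{u'}\geq0$ and $u+u'\in K^+$.

 Let $C_i$ be the closure of $K^+$. It is convex, spans $L$, and has
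 $\pr{C_i}{C_i}\geq0$. So $C_i\cap-C_i\subset\Rad$. It is $W$-invariant,
 because $\pr{s_\alpha u}u>0$ whenever $u\in K^+$ and
 $s_\alpha u\neq u$.

 The roots of $R_i\setminus\Delta$ lie in $\pm K^+$. Consider
 $\alpha_n\in R_i\cap\Delta$ with $\|\alpha_n\|\to\infty$. Choose a basis
 $(x_j)$ of $L$ in $K^+$. The numbers $\max_j|\pr{x_j}{\alpha_n}|$ are
 bounded away from zero, since the $\alpha_n$ are nonzero lattice vectors
 modulo $\Rad$. The vectors $x_j+\pr{x_j}{\alpha_n}\alpha_n$ lie in $C_i$.
 So every limit direction of the $\alpha_n$ lies in $\pm C_i$, and
 $I_i\subset C_i\cup-C_i$.

 Finally, let $e+\bZ\delta\subset R_i$ with $\delta\in\Rad$. If
 $e^2\geq0$, this set lies entirely in $K^+$ or in $-K^+$. If
 $e\in\Delta$, then $C_i$ contains
 $s_{e+k\delta}x_j=s_ex_j+k\pr{x_j}e\delta$ for all $j$ and $k$. In both
 cases $\bR\delta\subset C_i$.

 {\it Step 4: otherwise $K$ contains a positive definite plane.} Let
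 $x\in K^\circ$ and $u\in K\setminus\Rad$ be orthogonal. Points of $K$
 arbitrarily near $x$ pair with $u$ with either sign. Since $K$ is closed,
 it contains $x+\bR u$, and hence the span of $x$ and $u$. If $u^2>0$, we
 are done. If $u^2=0$, choose $x'\in K^\circ$ pairing nontrivially with
 both $x$ and $u$. Some $u'=u-cx$ with $c\neq0$ is orthogonal to $x'$. It
 lies in $K$ and has positive square, so we can use $x'$ and $u'$
 instead.

 {\it Step 5: if $K$ contains a positive definite plane $\Pi$, then (b)
 holds.} Write $L=\Pi\oplus\Pi^\perp$, and suppose that $p+n\in K$ with
 $0\neq p\in\Pi$ and $n\in\Pi^\perp$. Then $p+q+n\in K$ for every
 $q\in\Pi$ with $\pr pq>0$. Finitely many such steps, along an outward
 spiral, turn $p$ to any direction. So for every $0\neq p'\in\Pi$ we have
 $p'+\varepsilon n\in K$ for all small $\varepsilon>0$.

 By Step 2 and $K=-K$, this applies to $\pm n_j$ for some basis $(n_j)$ of
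 $\Pi^\perp$. Complete $p'$ to a basis $p',p''$ of $\Pi$. For small
 $\varepsilon$, the vectors $p'\pm\varepsilon n_j$ and
 $p'\pm\varepsilon p''$ lie in $K$ and pair positively with one another.
 So $K$ contains the convex cone they generate, which is a neighborhood of
 $p'$.

 It follows that the positive definite planes contained in $K$ form an
 open and closed subset of the space of all positive definite planes in
 $L$. This space is connected. So $K$ contains all vectors of positive
 square, and, being closed, all vectors of nonnegative square. For
 $Z\in\Omega$, the subspace $\Ker Z\cap L$ is therefore negative definite.
 It has codimension at most two in $L$, which proves (b).
\end{proof}

\subsection{Roots in the radical}

The Euler form does not detect morphisms from objects whose class lies in
$\Rad$. To control them, we imitate elementary modifications of sheaves
on curves. Fix $\sigma\in\Sigma$ such that $\theta=\img Z$ is rational on
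$\Lambda$, and let $\cA=\cP((0,1])$.

\begin{defin}
 A {\it point} is a stable object of phase one. It is {\it radical} if
 its class lies in $\Rad$. A nonzero $X\in\cP((0,1))$ is {\it minimal} if
 $\theta(A)=\theta(X)$ for every nonzero $A\subset X$ in $\cA$. Two
 objects are {\it linked} if some $\Hom^k$ between them is nonzero.
\end{defin}

Minimal objects are stable. Since $\theta(\Lambda)$ is discrete, every
object of $\cP((0,1))$ is an iterated extension of minimal ones: take a
nonzero subobject with least $\theta$, and enlarge it by the phase one
part of the quotient. So minimal objects and points generate $\cT$. As
$\cT$ is indecomposable, they form a connected graph $\Gamma$ under
linking.

Suppose that a minimal $X$ is linked to a point $F$. Since $\Hom(F,X)=0$,
at least one of $\Hom(X,F)$ and $\Hom^1(F,X)$ is nonzero. Both are if
$\pr{[X]}{[F]}=0$. The kernel of a nonzero map $X\to F$ is minimal. So is
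a nonsplit extension of $F$ by $X$, because it has no subobject of phase
one. We call these objects {\it modifications} of $X$ at $F$. They have
classes $[X]\mp[F]$ and are again linked to $F$. Iterating, we get
\begin{equation}\label{eq:string}
 [X]+\bZ[F]\subset R\quad\text{if $F$ is radical and linked to $X$.}
\end{equation}

Let a {\it curve} be a class of minimal objects under the equivalence
relation generated by modification. A nonzero map between minimal objects
is injective with cokernel in $\cP(1)$, so both lie on the same curve.
Therefore linked minimal objects on different curves have positive Mukai
pairing.

\begin{lem}\label{lem:graph}
 If there is no radical point, then $m\leq1$. Otherwise, the classes of
 all radical points lie on one line $\ell$, and every type satisfies (a)
 of Proposition \ref{prop:type} with $\ell\subset C_i$.
\end{lem}
\begin{proof}
 Call a connected set of points under linking a {\it block} if it is
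 maximal. By \eqref{eq:same}, a block is a single radical point or
 consists of points of a single type. If a minimal object is linked to
 some point of a block, then so is every object on its curve. Indeed, a
 modification at a point outside the block does not change the morphisms
 to the block, and both ends of a modification at $F$ are linked to $F$.
 We then say that the block {\it meets} the curve.

 Suppose that $X$ is linked to a point $F$ of type $i$. Then $[X]$, $[F]$,
 and one of $[X]\pm[F]$ are roots. The image of each root lies in a single
 summand of $\Lambda_\bR/\Rad$. So $X$ and its modification have classes
 in $R_i\cup R_0$, and not both in $R_0$. Hence, if a block of type $i$
 meets a curve, all classes on the curve lie in $R_i\cup R_0$, and some
 lie in $R_i$. In particular, no block of another type meets it. If only
 radical points meet a curve, its classes are congruent modulo $\Rad$. So
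 each curve has a well-defined type, or else all its classes lie in
 $R_0$.

 Delete the radical points from $\Gamma$. Each remaining component
 consists of points and curves of one type, or is a single curve with
 classes in $R_0$. Every type occurs, because the vertices of $\Gamma$
 span $\Lambda$. This proves the first assertion.

 Now suppose that radical points exist. Distinct ones are not linked to
 each other, so each remaining component has a curve met by one of them.
 Let $F$ be a radical point meeting a curve of type $i$. By
 \eqref{eq:string}, $e+\bZ[F]\subset R_i$ for some $e$. This excludes (b),
 and gives $[F]\in C_i\cap-C_i$. The map $Z$ is injective on the subspace
 $C_i\cap-C_i\subset J$, and $Z(F)$ is real. So all such classes $[F]$ are
 proportional.

 Next let two distinct radical points $F,F'$ meet a curve with classes in
 $R_0$. Then $R$ contains a coset of $\bZ[F]+\bZ[F']$. So $I$ contains the
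 span of $[F]$ and $[F']$, and again they are proportional. The second
 assertion follows from the connectedness of $\Gamma$.
\end{proof}

\begin{lem}\label{lem:zero}
 If the Mukai pairing is zero, then $\Lambda$ has rank at most two and
 $J=\Lambda_\bR$.
\end{lem}
\begin{proof}
 Here $\Omega=\Omega_0$. We claim that no $Z\in\Omega$ aligns two linearly
 independent roots $a$ and $b$. Otherwise, after a rotation and a
 perturbation, $\theta$ is rational and $Z(a),Z(b)<0$. By Proposition
 \ref{prop:inv}, $a$ and $b$ are then sums of classes of points. This
 contradicts Lemma \ref{lem:graph}. Since $R=-R$, the claim shows that
 $J$ contains the span of any two roots. It remains to bound the rank.

 Choose $\sigma$ with rational $\theta$ that has a point. If the rank were
 at least three, there would be minimal objects $X,X'$ whose classes are
 independent modulo $\ell$. Objects on different curves are not linked, so
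 every curve meets a point. By \eqref{eq:string}, $R$ contains
 $[X]+\bZ\delta$ and $[X']+\bZ\delta'$ for some nonzero
 $\delta,\delta'\in\ell$.

 Vary $\theta(X')$ in a small interval, keeping $\re Z$, $\theta(X)$, and
 $\theta|_\ell=0$ fixed. The slopes $\re Z/\theta$ of the roots in
 $[X]+\bZ\delta$ form a fixed arithmetic progression. For large $k$, the
 slope of $[X']+k\delta'$ sweeps out an interval longer than its step. So
 two independent roots become aligned, a contradiction.
\end{proof}

\subsection{Classification}

\begin{prop}\label{prop:shape}
 The period domain is as in (I) or (II) of the Main Theorem.
\end{prop}
\begin{proof}
 If $I\subset J'\subset J$ for a closed cone $J'$, then $\Omega$ is a
 component of $\{Z:\Ker Z\cap J'=0\}$. So it suffices to find such a $J'$
 of the form $C\cup-C$ with $C$ as in (I), or of the form $\{x^2\geq0\}$
 in signature $(2,n)$. In the latter case, $\Ker Z$ is negative definite
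 exactly when $Z$ is as in (II). The bound $\dim(C\cap-C)\leq2$ is
 automatic, since $Z\in\Omega$ is injective on every subspace of $J$.

 If $m=0$, take $C=\Lambda_\bR$, by Lemma \ref{lem:zero}. Let $m\geq1$.
 Any $\delta\in R_0$ is the class of an object that is stable for a
 rational central charge. After multiplying $Z$ by
 $-\overline{Z(\delta)}$, this object is a radical point, up to shift. By
 Lemma \ref{lem:graph}, if $R_0\neq\emptyset$, then every type satisfies
 (a), and every $C_i$ contains the span of $R_0$.

 Suppose that this span has dimension at least two. Then it is a plane on
 which each $Z\in\Omega$ is bijective. A larger convex cone would meet
 $\Ker Z$ nontrivially. So all the $C_i$ equal this plane, and we take it
 for $C$.

 Otherwise, some $\sigma\in\Sigma$ has rational $\theta$ that is nonzero
 on $R_0$. It has no radical point, so $m=1$ by Lemma \ref{lem:graph}. If
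 (a) holds, take $C=C_1$. If (b) holds, then $R_0=\emptyset$ and
 $L=\Lambda_\bR$.
\end{proof}

\begin{lem}\label{lem:circle}
 If (I) holds with $C=0$, then $\Omega=\Hom(\Lambda,\bC)$. In all other
 cases, $\Omega$ is the product of $\bC^*$, acting by scalars, and a
 contractible space. If $C\cap-C=0$, then $\Omega$ is the whole set
 $\{Z:\Ker Z\cap C=0\}$.
\end{lem}
\begin{proof}
 For $0\neq x\in J$, we have $\Omega\cong\bC^*\times\{Z\in\Omega:Z(x)=1\}$.
 In case (II), $\Omega$ is a principal $\operatorname{GL}^+(2,\bR)$-bundle
 over the contractible space of positive definite planes, so the second
 factor is contractible.

 In case (I) with $C\neq0$, take $0\neq x\in C$, in $C\cap-C$ if possible.
 Consider the $Z$ with $Z(x)=1$ and $\Ker Z\cap C=0$. If $-x\in C$, the
 second condition says that $\img Z$ has constant nonzero sign on the
 connected components of $C\setminus\bR x$. So each component of the set
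 of such $Z$ is convex. If $C\cap-C=0$, then $Z(u)\notin\bR_{\leq0}$ for
 $0\neq u\in C$, as otherwise some $u+tx$ with $t\geq0$ would lie in
 $\Ker Z$. So the set of such $Z$ is star-shaped about any real $Z$ that is
 positive on $C\setminus0$ and has $Z(x)=1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
 By Propositions \ref{prop:cover} and \ref{prop:shape}, only the assertion
 on the group remains. Let $G$ be generated by $[2]$ and the functors
 $T_S^2$ of Lemma \ref{lem:meridian}. It acts trivially on $\Lambda$ and
 preserves $\Sigma$, so it acts by deck transformations. By Lemma
 \ref{lem:circle}, $\pi_1(\Omega_0)$ is generated by conjugates of small
 loops around the $\alpha^\perp$ and by the loop $e^{2\pi it}Z$. Every lift
 of such a generator has both ends in one $G$-orbit. So $G$ is transitive
 on the fibers.

 It remains to see that every spherical $S$ that is stable at some
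 $\sigma\in\Sigma$ occurs, up to shift, in Lemma \ref{lem:meridian}. Put
 $\alpha=[S]$. After a perturbation and a rotation, $S$ has phase zero, and
 $\img Z$ vanishes on no lattice vector outside $\bZ\alpha$. By Proposition
 \ref{prop:flow}, the path $Z\circ g_{\alpha,t}$, $0\leq t<1/2$, lies in
 $\Omega_0$ and tends to a general point of $\alpha^\perp\cap\Omega$. By
 (F3), $S$ remains stable along its lift.
\end{proof}

\begin{cor}\label{cor:contr}
 If $\cT$ has no spherical objects, then every component of
 $\Stab_\Lambda(\cT)$ is the universal covering of its period domain, and
 is contractible.
\end{cor}
\begin{proof}
 Here $\Omega_0=\Omega$, and $I\supset R$ is nonzero. So $\Omega$ is
 homotopy equivalent to a circle. The generator of its fundamental group
 acts on $\Sigma$ by $[\pm2]$, which has infinite order.
\end{proof}

\begin{cor}\label{cor:hodge}
 Let $\Lambda$ be the numerical Grothendieck group of $\cT$. Then either
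 (II) holds, or $\Sigma$ contains a stability condition whose heart is a
 single slice $\cP(1/2)$. Such a heart has finite length and is a union of
 categories of nilpotent modules over preprojective algebras.

 If $\cT$ is the perfect derived category of a smooth proper dg algebra,
 then (II) holds for every component. In particular, such a $\cT$ can have
 a numerical stability condition only if $\Lambda$ has signature $(2,n)$.
\end{cor}
\begin{proof}
 Suppose that (I) holds. As $\Rad=0$, we have $C\cap-C=0$. Choose a real
 $\theta$ that is positive on $C\setminus0$ and nonzero on $\Delta$. By
 Lemma \ref{lem:circle}, $i\theta\in\Omega_0$. A lift of $i\theta$ to
 $\Sigma$ has heart $\cP(1/2)$, which is described by Theorem
 \ref{thm:formal}.

 Suppose also that $\cT$ is smooth and proper. It has a generator, so this
 heart has finitely many simple objects. Their sum $S$ generates $\cT$. By
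 Theorem \ref{thm:formal}, the algebra $B=\oplus_k\Hom^k(S,S)$, with zero
 differential, is then smooth. Hence the module $B^0=B/B^{>0}$ is perfect,
 and $\operatorname{Tor}^B(B^0,B^0)$ is finite-dimensional. So $B$ has
 finite global dimension. This is impossible, because by Serre duality $B$
 is a Frobenius algebra, and it is not semisimple.
\end{proof}

\end{document}
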